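\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\Cleave}{\mathrm{Cleave}}
\newcommand{\Conj}{\mathrm{Conj}}
\newcommand{\Abn}{\mathrm{Abn}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Local structure of sub-Riemannian cut loci in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Angulo Ardoy and Guijarro described the cut locus of a Finsler manifold up to codimension $3$. We extend their results to every codimension and to smooth sub-Riemannian and sub-Finsler manifolds, where the exponential map need not be regular in the sense of Warner. The endpoints of minimizing geodesics that are conjugate of order $k\ge1$ and not abnormal form a set of dimension at most $n-k-1$. For the cut locus of a point in a sub-Riemannian manifold of step $2$, no hypothesis on abnormal minimizers is needed: their endpoints have codimension at least $3$. Both bounds are sharp. Wherever the distance is locally Lipschitz, the cut locus is a smooth hypersurface outside a closed set of local Minkowski dimension at most $n-2$.
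\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size of the degenerate part of a \textbf{cut locus}. Outside a set of codimension $2$, the cut locus of a smooth Finsler $n$-manifold is a hypersurface. Angulo Ardoy went one step further in his thesis \cite[Theorems 3.1.1 and 3.1.2]{A} and in a paper with Guijarro \cite{AG}. The points reached by a minimizing geodesic that is conjugate of order at least $2$ form a set of Hausdorff dimension at most $n-3$, and only four types of cut points remain outside a set of that dimension.

The last chapter of \cite{A} conjectures the bound $n-k-1$ for order $k$. It also records the suggestion, by Delano\"e and others, of carrying the study over to \textbf{sub-Riemannian geometry}. The other main topic of the thesis, the Ambrose conjecture, has been settled by Lytchak and Petrunin \cite{LP} and is not considered here.

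We prove the structure theorem in all codimensions for sub-Finsler manifolds, of which Finsler manifolds are the simplest case. There are two new difficulties. First, the arguments of \cite{A} rest on Warner's transversality property \cite{W}: along a geodesic, the Jacobian of the exponential map vanishes to order exactly $k$ at a conjugate point of order $k$. This property can now fail, even for minimizing geodesics. We show that where it fails, the missing codimension is supplied by the Lie brackets of the horizontal fields. Second, there may be abnormal minimizers. In step $2$ we control them by counting dimensions under the iterates of a Volterra operator.

\subsection*{Summary of results}
\begin{itemize}
\item The bound $n-k-1$ in sub-Finsler manifolds: Theorem \ref{conj}.
\item A description of the cut locus in every codimension: Theorem \ref{strata}.
\item Codimension $3$ for abnormal minimizers in step $2$: Theorem \ref{step2}.
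\item Minkowski dimension of the degenerate part of the cut locus: Theorem \ref{mink}.
\item The list of points up to codimension $3$, and integrality of the dimension: Corollaries \ref{codim3} and \ref{integer}.
\end{itemize}

\section{Statements of results}

\subsection{Setting}
All data are $C^\infty$. We fix:
\begin{itemize}
\item A connected manifold $M$ of dimension $n\ge2$, a vector bundle $E\to M$ and a bundle map $f:E\to TM$. We put $\D_q=f(E_q)$. A local frame of $E$ gives vector fields $X_1,\dots,X_m$. We assume that they are \emph{bracket generating}: together with their iterated brackets they span $TM$.
\item A Finsler norm $\varphi$ on $E$, not necessarily reversible. Off the zero section, $\varphi^2$ is smooth and has positive definite Hessian along the fibres. A horizontal curve $\dot\gamma=f(c)$, with \emph{control} $c$, has length $\int\varphi(c)$. We assume that the closed forward and backward balls of the resulting distance $d$ are compact.
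\item A properly embedded submanifold $N\ne M$, possibly a point, and the function $u=d(N,\cdot)$. A \emph{minimizer} is a shortest horizontal curve from $N$ to a point outside $N$.
\end{itemize}
The manifold is \emph{Finsler} if $f$ is the identity, and \emph{sub-Riemannian} if $\varphi$ is Euclidean. It has \emph{step $2$ at $q$} if $f$ is injective at $q$ and the fields $X_i$, $[X_i,X_j]$ span $T_qM$. The singular sets of the Hamilton--Jacobi problems in \cite{A} are Finsler cut loci \cite[\S2.1]{A}, so they are included.

Let $H(q,\xi)=\varphi^*(f^*\xi)$, where $\varphi^*$ is the dual norm. Let $\Sigma$ be the set of covectors conormal to $N$ with $H=1$, and put $V=(0,\infty)\times\Sigma$. A point $x=(t,\lambda)\in V$ is called a \emph{ray}. The Hamiltonian flow of $H$ takes $\lambda$, in time $t=t(x)$, to a covector $\xi(x)$ based at a point $F(x)$. The map $F:V\to M$ is the \emph{exponential map}. The minimizing rays form the sets
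\[
Q=\{x\in V: t(x)=u(F(x))\},\qquad Q_q=Q\cap F^{-1}(q).
\]
Let $K_x\subset T^*_{F(x)}M$ be the annihilator of the image of $dF_x$. Its dimension is the \emph{order} of $x$, and $x$ is \emph{conjugate} if the order is positive.

A minimizer is \emph{normal} if it is the projection of a ray. Its \emph{order} is then the least order of such a ray. Let $\End$ be the map that sends an initial point in $N$ and a control to the final point of the curve. The \emph{corank} of a minimizer is the corank of $d\End$ at it, and the minimizer is \emph{abnormal} if its corank is positive. A minimizer can be both normal and abnormal. If it is not abnormal, it is the projection of exactly one ray. Finsler manifolds have no abnormal minimizers.

\begin{dfn}
$\Abn$ is the set of endpoints of abnormal minimizers. $\Conj_k$ is the set of endpoints of minimizers that are not abnormal and have order at least $k$.

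A point $q\notin N\cup\Abn$ is \emph{regular} if $Q_q$ consists of one non-conjugate ray. It is a \emph{cleave point} if $Q_q$ consists of two non-conjugate rays. The \emph{cut locus} $\Cut$ is the set of points of $M\setminus N$ that are not regular, and $\Cleave$ is the set of cleave points.
\end{dfn}

We write $\dim$ for Hausdorff dimension, with the convention that a negative bound means that the set is empty. Dimensions and Lipschitz conditions refer to local coordinates, not to $d$.

\subsection{Results}

\begin{theorem}[Conjugate points of order $k$]\label{conj}
For every $k\ge1$, $\dim\Conj_k\le n-k-1$.
\end{theorem}

The Finsler case is Conjecture 6.1.1 of \cite{A}. The next result considers together all the rays that reach a point. Let $W_q\subset T^*_qM$ be spanned by the spaces $K_x$ and the differences $\xi(x)-\xi(x')$, for $x,x'\in Q_q$. Let $\D_q^\perp$ be the annihilator of $\D_q$.

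\begin{theorem}[The cut locus in every codimension]\label{strata}
For every $j\ge1$,
\begin{align*}
\dim\{q:\dim W_q\ge j\}&\le n-j,\\
\dim\{q:\dim (W_q\cap\D_q^\perp)\ge j\}&\le n-j-1.
\end{align*}
In particular, the endpoints of normal minimizers of corank at least $r\ge1$ form a set of dimension at most $n-r-1$.
\end{theorem}

\begin{theorem}[Step $2$]\label{step2}
Let $N=\{p\}$.
\begin{enumerate}
\item[(a)] If $M$ has step $2$ at $p$, the endpoints of normal minimizers of corank at least $r\ge1$ form a set of dimension at most $n-r-2$.
\item[(b)] Let $M$ be sub-Riemannian, of step $2$ at every point, so that all minimizers are normal. Then $\dim\Abn\le n-3$. Moreover, the endpoints of all minimizers of order at least $k\ge1$, abnormal or not, form a set of dimension at most $n-k-1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Minkowski dimension]\label{mink}
Let $C\subset M\setminus N$ be compact. Assume that $C\cap\Abn=\emptyset$, or that $u$ is Lipschitz near $C$. Then $C\cap\Conj_k$ has upper Minkowski dimension at most $n-k-1$ for $k\ge1$, and $C\cap(\Cut\setminus\Cleave)$ has upper Minkowski dimension at most $n-2$.
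\end{theorem}

In a sub-Riemannian manifold of step $2$, the distance from $p$ is locally Lipschitz on $M\setminus\{p\}$ (see \cite{AL} and \cite[Chapter 12]{ABB}). So Theorem \ref{mink} applies there to every compact subset of $M\setminus\{p\}$.

\begin{cor}[Structure up to codimension $3$]\label{codim3}
Assume that there are no abnormal minimizers, or that $M$ is sub-Riemannian of step $2$ and $N$ is a point. Then $\Cut$ is the union of the following sets, of which only the last meets $\Abn$:
\begin{itemize}
\item \textbf{Cleave points}, which form a smooth hypersurface.
\item \textbf{Edge points}, with a single minimizer, of order $1$.
\item \textbf{Degenerate cleave points}, with two minimizers whose larger order is $1$, and with $\dim W_q\le2$.
\item \textbf{Crossing points}, with three or more minimizers, all of order at most $1$, and with $\dim W_q\le2$.
\item A \textbf{remainder} of dimension at most $n-3$.
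\end{itemize}
The union of the last four sets is closed in $M\setminus N$, and its compact subsets have upper Minkowski dimension at most $n-2$.
\end{cor}

A sub-Riemannian manifold is \emph{ideal} if no shortest curve between two distinct points is abnormal. Contact structures are ideal, and so are generic structures of rank at least $3$ \cite{CJT}.

\begin{cor}\label{integer}
Let $M$ be ideal, let $N$ be a point, and let $U$ be an open set that meets $\Cut$. Then $\dim(\Cut\cap U)=n-k-1$, where $k\ge0$ is the least order of a minimizer ending in $\Cut\cap U$. In particular this dimension is an integer.
\end{cor}

\subsection{Examples}

First, the bounds are attained. For a point of $S^{k+1}\times\RR^{n-k-1}$, the set $\Conj_k$ is a copy of $\RR^{n-k-1}$. For the orthonormal fields $\partial_x$ and $\partial_y+\sum_{i=1}^r x^{i+1}\partial_{z_i}$ on $\RR^{r+2}$, the segments of the $y$-axis are normal minimizers of corank $r$. Products with Euclidean spaces then give equality in the bound $n-r-1$. In the product of the Heisenberg group with $\RR^{n-3}$, the segments in the second factor are abnormal minimizers, so $\dim\Abn=n-3$ for $n\ge4$.

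Second, Theorem \ref{step2} does not extend to all abnormal curves. Let $\beta$ be a contact form on $\RR^3$, and let $\D=\ker(dz-x\beta)$ on $\RR^3\times\RR^2_{x,z}$. This distribution has step $2$. The Legendrian curves in $\{x=z=0\}$ are abnormal, and those starting at one point fill a set of codimension $2$.

Third, Theorem \ref{conj} is false without bracket generation. Use coordinates $(s,x,z)\in\RR\times\RR^k\times\RR^{n-k-1}$, with $k\le n-2$. Take a continuous function $h(z)\in[1,2]$ whose graph has dimension $n-k$. Take a smooth function $b(s,z)\in[-1,1]$ that vanishes exactly on this graph, and to infinite order. Declare the fields $\partial_s$, $b\,\partial_{x_i}$ orthonormal. For $\zeta\in\RR^k$ with $|\zeta|\le1/2$, the function
\[
w_\zeta=s+\la\zeta,x\ra+\int_s^{h(z)}\Big(1-\sqrt{1-b(s',z)^2|\zeta|^2}\Big)\,ds'
\]
is smooth in all its variables, because the integrand is flat on the graph. It satisfies $H(dw_\zeta)=1$.

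Put $w=\min_\zeta w_\zeta$. Near $\{s=0,\,x=0\}$ the minimum is nondegenerate, so $\{w=0\}$ is a smooth graph $s=\sigma(x,z)\ge0$ there. Let $N$ be the graph of $\sigma$ multiplied by a cutoff function equal to $1$ near $x=0$. Then $N\subset\{w\le0\}$, so $u\ge w$. There are no abnormal minimizers, as $N$ is transversal to $\partial_s$. The equation $\partial_\zeta w_\zeta=0$ is preserved along the horizontal gradient lines of $w_\zeta$. Hence a $k$-parameter family of minimizers, indexed by small $\zeta$, ends at each point $(h(z),0,z)$. These points form a set of dimension $n-k$.

Finally, repeat the last construction in the plane, without the variable $z$, with $h=1$ and with $b=s-1$ near its only zero. The fields are now bracket generating. The segment from $(0,0)$ to $(1,0)$ is a minimizer of order $1$. Along it, the Jacobian of $F$ is proportional to $\int_s^1b^2$, which has a triple zero at $s=1$. So Warner's property does fail in our setting.

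\subsection{Relation to previous results in the literature}

For Riemannian and Finsler manifolds, the case $k=1$ of Theorem \ref{conj} is classical; see \cite{IT,MM,AG,BP}. The case $k=2$ and the terminology of Corollary \ref{codim3} come from \cite{A,AG}. Those works also treat balanced split loci, which we do not consider. The bound $n-j$ for points where the differences $\xi(x)-\xi(x')$ alone span $j$ dimensions is a property of semiconcave functions, and it comes with rectifiability \cite{AAC}. Corollary \ref{integer} extends the Riemannian theorem of Itoh and Tanaka \cite{IT}.

Rifford and Tr\'elat \cite{RT} obtained estimates in low codimension for sub-Riemannian cut loci without abnormal minimizers. In step $2$, Sard's theorem shows that $\Abn$ has measure zero. Codimension $3$ is known for \emph{Carnot groups} of step $2$, where it holds for all abnormal curves: see \cite{LMOPV} for free groups and \cite{BNV} in general. Our second example shows that this stronger statement does not pass to manifolds.

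Several ideas in the proofs are borrowed. The combination of a vanishing second differential with Sard's theorem is the treatment of ``type 4'' points in \cite[\S3.2]{A}. Restrictions that minimality places on sub-Riemannian singularities appear in \cite{BBCN}. The comparison curves in Lemma \ref{cubic} are those used to prove semiconcavity \cite{CR}. Identity \eqref{optical} is a degenerate form of the condition satisfied by optical caustics \cite{Ch}. Lemma \ref{bracket} is modelled on Derridj's theorem on the characteristic points of a smooth hypersurface \cite{D}, although our sets need not be rectifiable. All the covering estimates rest on a theorem of Yomdin \cite{Y,YC}.

\section{Preliminaries}

\subsection{Multipliers}

We recall some standard facts (see \cite[Chapter 8]{ABB}). A minimizer $\gamma$ is an embedded arc, so $E$ is trivial near it. Parametrize $\gamma$ on $[0,1]$ with constant speed. Its control is then bounded away from zero, so $\End$ and the length $\ell$ are smooth near $\gamma$ in $N\times L^\infty([0,1],\RR^m)$. The rays over $\gamma$ correspond, through $x\mapsto\xi(x)$, to the Lagrange multipliers
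\begin{equation}\label{mult}
d\ell=\xi\circ d\End .
\end{equation}
This identity also holds at nearby rays, whether they minimize or not.

The annihilator $\mathrm{Ab}_\gamma$ of the image of $d\End$ consists of the final values of those solutions of the adjoint equation $\dot\eta=-(\sum c_iDX_i)^T\eta$ that annihilate $TN$ at time $0$ and $\D$ at all times. Since $F$ factors through $\End$,
\begin{equation}\label{ab}
\mathrm{Ab}_\gamma\subset K_x\cap\D^\perp_{F(x)}\quad\text{for every ray $x$ over $\gamma$.}
\end{equation}

\begin{lem}\label{compact}
$\Abn$ is closed in $M\setminus N$. If $C$ is as in Theorem \ref{mink}, there is a compact set $Q_C\subset Q\cap F^{-1}(C)$ that contains a ray over every minimizer ending in $C$.
\end{lem}

\begin{proof}
Let $\gamma_i$ be minimizers whose endpoints converge in $M\setminus N$. A subsequence converges uniformly to a minimizer $\gamma$, with weak-$*$ convergence of the controls. The linearized flows then converge uniformly, so $d\End_{\gamma_i}\to d\End_\gamma$. The differentials $d\ell_{\gamma_i}$ are bounded. If $\gamma$ is not abnormal, it follows that $\gamma_i$ is not abnormal for large $i$, and that the multipliers are bounded. This proves the first claim, and it bounds the multipliers over $C$ when $C\cap\Abn=\emptyset$.

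Suppose that $u$ is $\Lambda$-Lipschitz near the endpoint $q$ of $\gamma$. Nearby curves satisfy $\ell\ge u\circ\End\ge\ell(\gamma)-\Lambda|\End-q|$. Thus $|d\ell(w)|\le\Lambda|d\End(w)|$ for every variation $w$, and \eqref{mult} has a solution with $|\xi|\le\Lambda$.

A minimizing ray is recovered continuously from $(F,\xi)$ by flowing backwards for time $u(F)$. So the minimizing rays over $C$ with a given bound on $\xi$ form a compact set.
\end{proof}

Let $q$ be a regular or cleave point. By the lemma, the minimizing rays of nearby points are close to $Q_q$. So near $q$ the function $u$ is the minimum of one or two smooth functions $u_i=t\circ F^{-1}$. Their differentials at $q$ are the covectors $\xi(x)$, $x\in Q_q$, which are distinct. Hence the regular points form an open set, $\Cleave$ is locally the hypersurface $\{u_1=u_2\}$, and $\Cut\setminus\Cleave$ is closed in $M\setminus N$.

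\subsection{Special coordinates}

We work in a chart of $M$ on which $E$ is trivial, and identify vectors with covectors. Thus $f^*v=(\la v,X_i\ra)_{i\le m}$. The flow of $H$ preserves the form $\xi\,dq$, which vanishes on $\Sigma$. Therefore
\begin{equation}\label{gauss}
dt=\la\xi,dF\ra .
\end{equation}
In particular $(F,\xi)$ is a Lagrangian immersion, and every order is at most $n-1$.

\begin{lem}\label{coords}
Near any ray there is $L\in\RR$ such that $y=LF-\xi$ is a coordinate system on $V$. In these \emph{special coordinates},
\[
F=\nabla S,\qquad\text{where}\quad S=t+\la F,y\ra-\tfrac L2|F|^2 .
\]
Put $A=D^2S=dF$. There is a smooth vector field $\rho$ such that, for unit vectors $v$ and locally uniformly in $y$,
\begin{equation}\label{riccati}
|f^*v|^2=O\big(|D^3S(v,v,\rho)|+|Av|\big).
\end{equation}
\end{lem}

\begin{proof}
The Lagrangian condition says that $dF^Td\xi$ is symmetric. So for complex vectors $w\neq0$ we have $|(i\,dF-d\xi)w|^2=|dFw|^2+|d\xi w|^2>0$. The polynomial $\det(L\,dF-d\xi)$ is thus nonzero at $L=i$, and hence at some real $L$. From \eqref{gauss} we get $dS=\la F,dy\ra$.

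Put $\mathsf h=H^2/2$ and $\rho=\mathsf h_q+L\mathsf h_\xi$. Differentiating $\mathsf h(\nabla S,L\nabla S-y)=1/2$ twice in the direction $v$ gives
\begin{equation}\label{optical}
D^3S(v,v,\rho)+\mathsf h_{\xi\xi}(v,v)=O(|Av|).
\end{equation}
Finally, $\mathsf h_{\xi\xi}(v,v)$ is a positive definite form in $f^*v$.
\end{proof}

Since $A$ is symmetric, $K_x=\ker A$.

\begin{lem}\label{cubic}
Let $x\in Q$ lie over a minimizer that is not abnormal. Then, at $x$, the trilinear form $D^3S$ vanishes on $\ker A$.
\end{lem}

\begin{proof}
Put $q=F(x)$, and let $x'$ be near $x$. As $\End$ is a submersion, a change of size $O(|F(x')-q|)$ in the initial point and control of $x'$ gives a curve that ends at $q$. By \eqref{mult}, the function $\ell-\la\xi(x'),\End\ra$ is critical at the curve of $x'$. Hence
\[
g(x'):=t(x')+\la\xi(x'),q-F(x')\ra-u(q)\ge-O(|F(x')-q|^2).
\]
Take $x'=y+sv$, where $y$ is the coordinate of $x$ and $v\in\ker A$. Then $F(x')-q=\frac{s^2}2D^3S(v,v,\cdot)+O(s^3)$, so $g\ge-O(s^4)$. We have $g=0$ at $s=0$. Using \eqref{gauss} and $d\xi/ds=-v+O(s)$, we find
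\[
\frac{dg}{ds}=\Big\la\frac{d\xi}{ds},\,q-F(x')\Big\ra=\frac{s^2}2D^3S(v,v,v)+O(s^3).
\]
Since $s$ may have either sign, $D^3S(v,v,v)=0$. The claim follows by polarization.
\end{proof}

\section{Two covering lemmas}

From now on $\delta\to0$, and the constants in $O(\cdot)$ depend neither on $\delta$ nor on the point considered.

\begin{dfn}
A family of sets $B_\delta\subset\RR^n$ is \emph{$j$-thin} if, for every $\varepsilon>0$, $B_\delta$ can be covered by $O(\delta^{-j-\varepsilon})$ balls of radius $\delta$.
\end{dfn}

Finite unions of $j$-thin families are $j$-thin. A set contained in all members of a $j$-thin family has upper Minkowski dimension at most $j$.

We use the following case of Yomdin's quantitative Sard theorem \cite{Y}, \cite[Chapters 7 and 9]{YC}.
\begin{quote}
Let $P:\RR^d\to\RR^n$ be polynomial of degree at most $D$, and let $0<\delta<1$. Consider the points of a unit cube at which $dP$ has norm at most $\Lambda$ and is within $\Lambda\delta$ of a linear map of rank at most $j$. Their image can be covered by $C(d,n,D,\Lambda)\,\delta^{-j}$ balls of radius $\delta$.
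\end{quote}

Let $Z\subset\RR^d$ be compact. Let $\Phi$ and $\Psi$ be smooth maps from a neighbourhood of $Z$ to $\RR^n$ and $\RR^l$. We think of $\Psi=0$ as a constraint. Given an exponent $a\ge1$, a vector $w$ is \emph{admissible} at $z$ if
\[
|w|\le1,\qquad |d\Psi_z(w)|\le\delta^a .
\]

\begin{lem}\label{sard}
Let $Z_\delta\subset Z$ be sets on which $\Psi=O(\delta^a)$. Assume that for each $z\in Z_\delta$ there is a subspace $P_z$ of dimension at most $j$ such that $\operatorname{dist}(d\Phi(w),P_z)=O(\delta)$ for all admissible $w$.
\begin{enumerate}
\item[(a)] The family $\Phi(Z_\delta)$ is $j$-thin.
\item[(b)] Call $z$ \emph{full} if every vector of $P_z$ of norm at most $\delta$ is the orthogonal projection of $d\Phi(w)$ for an admissible $w$. If $j\ge1$, the points that are not full have $(j-1)$-thin image.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\Pi$ be the orthogonal projection onto $P_z$. By hypothesis, the linear map $(w,\delta^{-a}d\Psi(w))\mapsto(I-\Pi)d\Phi(w)$ has norm $O(\delta)$. Extend it to $\RR^d\times\RR^l$ with the same norm. This gives bounded matrices $B_0,B$, depending on $z$ and $\delta$, such that
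\[
(I-\Pi)d\Phi_z=\delta B_0+\delta^{1-a}B\,d\Psi_z .
\]
Now regard $B$ as an independent variable, and put
\[
G(z,B)=\Phi(z)-\delta^{1-a}B\,\Psi(z).
\]
At the pairs $(z,B)$ just found, $G=\Phi(z)+O(\delta)$ and $dG=\Pi\,d\Phi+O(\delta)$. The derivative in $B$ is part of the error, because $\Psi=O(\delta^a)$.

These pairs lie in a fixed compact subset of some $\RR^{d'}$, near which the derivatives of $G$ of each order are $O(\delta^{1-a})$. Cover this set with $O(\delta^{-\varepsilon})$ cubes of side $\delta^{\varepsilon/d'}$. On each cube, the Taylor polynomial of $G$ of a fixed degree $D\ge ad'/\varepsilon$ approximates $G$ within $O(\delta)$ in the $C^1$ norm. By Yomdin's theorem each cube contributes $O(\delta^{-j})$ balls.

(b) The vectors $\Pi\,d\Phi(w)$, with $w$ admissible, form a compact, convex, symmetric subset of $P_z$. If it misses a vector of norm at most $\delta$, it lies in a slab $|\la e,\cdot\ra|\le\delta$ with $e\in P_z$ a unit vector. Apply (a) to the subspaces $P_z\cap e^\perp$.
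\end{proof}

\begin{cor}\label{exact}
The points at which $\Psi=0$ and $\dim d\Phi(\ker d\Psi)\le j$ have an image under $\Phi$ of dimension at most $j$.
\end{cor}

\begin{proof}
Split these points into countably many relatively compact sets, on each of which the nonzero singular values of $d\Psi$ are bounded away from zero. For $a=1$, admissible vectors are within $O(\delta)$ of $\ker d\Psi$. Apply Lemma \ref{sard}(a).
\end{proof}

The next lemma is where the brackets enter. We say that a one-form is \emph{generated by $\Psi$} if it equals $\sum\Psi_i\alpha_i+\sum g_i\,d\Psi_i$, with smooth one-forms $\alpha_i$ and smooth functions $g_i$.

\begin{lem}\label{bracket}
Let $\Phi$ take values in our chart of $M$. Let $v_1(z),\dots,v_k(z)$ be covectors at $\Phi(z)$, smooth in $z$, such that the forms $\theta_i=\la v_i,d\Phi\ra$ are generated by $\Psi$. Fix $b\ge0$, and put
\[
Z_\delta=\{z\in Z:\ |\Psi|\le\delta^a,\ |v_1\wedge\dots\wedge v_k|\ge\delta^b\}.
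\]
If $a$ is large enough, then:
\begin{enumerate}
\item[(a)] $\Phi(Z_\delta)$ is $(n-k)$-thin.
\item[(b)] For $k<n$, the points of $Z_\delta$ at which $|f^*v_i|\le\delta^a$ for all $i$ have $(n-k-1)$-thin image.
\end{enumerate}
\end{lem}

\begin{proof}
Put $P_z=\bigcap\ker v_i$. On $Z_\delta$, every vector $Y$ satisfies
\begin{equation}\label{dist}
\operatorname{dist}(Y,P_z)=O\big(\delta^{-b}\max_i|\la v_i,Y\ra|\big).
\end{equation}
For admissible $w$ we have $\theta_i(w)=O(\delta^a)$. So (a) follows from Lemma \ref{sard}(a) when $a\ge b+1$.

For (b), choose $s$ so that the brackets of the $X_j$ of length at most $s$ span $TM$ over $\Phi(Z)$. Let $\Psi_\nu$ consist of $\Psi$ and of all the functions $\la v_i,Y\circ\Phi\ra$, where $Y$ is a bracket of length at most $\nu$. Put
\[
a_s=b+1,\qquad a_\nu=a_{\nu+1}+b+3\quad(1\le\nu<s),
\]
and take $a>a_1$. For small $\delta$, the points in (b) satisfy $|\Psi_1|\le\delta^{a_1}$ and $|\Psi_s|>\delta^{a_s}$. So for each of them there is $\nu<s$ with
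\begin{equation}\label{gap}
|\Psi_\nu|\le\delta^{a_\nu},\qquad|\Psi_{\nu+1}|>\delta^{a_{\nu+1}}.
\end{equation}
Fix $\nu$ and put $\tau=\delta^{a_\nu}$. We apply Lemma \ref{sard} to the points that satisfy \eqref{gap}, with constraint $\Psi_\nu$ and exponent $a_\nu$.

Since $\theta_i$ is generated by $\Psi$, admissible vectors $w,w'$ satisfy $\theta_i(w)=O(\tau)$ and
\begin{equation}\label{dtheta}
d\theta_i(w,w')=\la dv_i(w),d\Phi(w')\ra-\la dv_i(w'),d\Phi(w)\ra=O(\tau).
\end{equation}
By \eqref{dist}, $d\Phi(w)$ is within $O(\tau\delta^{-b})=O(\delta)$ of $P_z$. By Lemma \ref{sard}(b), it is enough to show that no point is full when $\delta$ is small.

Suppose that $z$ is full. Let $Y,Y'$ be brackets of length at most $\nu$. They are also within $O(\tau\delta^{-b})$ of $P_z$. So, for a small fixed $c_0>0$, there are admissible $w,w'$ with
\[
d\Phi(w)=c_0\delta\,Y+O(\tau\delta^{-b}),\qquad d\Phi(w')=c_0\delta\,Y'+O(\tau\delta^{-b}).
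\]
The function $\la v_i,Y'\circ\Phi\ra$ is a component of $\Psi_\nu$, so its derivative along $w$ is $O(\tau)$. This gives
\[
\la dv_i(w),Y'\ra=-c_0\delta\,\la v_i,DY'\cdot Y\ra+O(\tau\delta^{-b}).
\]
The same holds with $(w,Y)$ and $(w',Y')$ exchanged. Substituting in \eqref{dtheta}, we get
\[
c_0^2\delta^2\,\la v_i,[Y,Y']\ra=O(\tau\delta^{-b}).
\]
Hence $\Psi_{\nu+1}=O(\tau\delta^{-b-2})=O(\delta^{a_{\nu+1}+1})$, which contradicts \eqref{gap}.
\end{proof}

\section{Conjugate points in the cut locus}

We prove an approximate form of Theorem \ref{conj}. It will also serve for pairs of minimizers that are very close to each other.

\begin{prop}\label{approx}
Let $O$ be a closed ball in a domain of special coordinates, and let $1\le k<n$. Let $O_\delta$ be the set of $y\in O$ for which there are orthonormal vectors $v_1,\dots,v_k$ with
\[
|A(y)v_i|\le\delta^a,\qquad|D^3S(y)(v_i,v_j,v_l)|\le\delta^a\qquad\text{for all }i,j,l.
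\]
If $a$ is large enough, $F(O_\delta)$ is $(n-k-1)$-thin.
\end{prop}

\begin{proof}
Use the variables $z=(y,v_1,\dots,v_k)$, with $\Phi=F(y)$ and $\Psi=(A(y)v_i)_i$. The forms $\la v_i,d\Phi\ra=\la Av_i,dy\ra$ are generated by $\Psi$. Let $a_0$ be an exponent given by Lemma \ref{bracket} for $b=0$. Take $a\ge2a_0+3$, and put $\tau=\delta^a$.

Let $z$ satisfy the conditions of the statement. Let $K$ be the span of the $v_i$, and put $P_z=K^\perp$. Since $A$ is symmetric, it maps the unit ball to within $O(\tau)$ of $P_z$. So Lemma \ref{sard}(b) disposes of the points that are not full. We claim that full points satisfy $|f^*v_i|\le\delta^{a_0}$ for all $i$ when $\delta$ is small. Lemma \ref{bracket}(b) then disposes of them too.

Let $z$ be full, and write admissible vectors as $(\dot y,\dot v_1,\dots,\dot v_k)$. For $e\in P_z$ there is one with $\la e,A\dot y\ra=\delta|e|$. By symmetry of $A$,
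\begin{equation}\label{lower}
|Ae|\ge\delta|e|\qquad(e\in P_z).
\end{equation}
For a small fixed $c_0>0$, there is also an admissible vector with $A\dot y=c_0\delta A\rho+O(\tau)$. Write
\[
\dot y=c_0\delta\rho+\kappa+e,\qquad\kappa\in K,\quad e\in P_z .
\]
Then $Ae=O(\tau)$, so $e=O(\tau/\delta)$ by \eqref{lower}.

Admissibility gives $D^3S(v_i,\dot y,\cdot)+A\dot v_i=O(\tau)$. Pairing with $v_i$, we get $D^3S(v_i,v_i,\dot y)=O(\tau)$. By hypothesis, $D^3S(v_i,v_i,\kappa)=O(\tau)$ as well. Therefore $D^3S(v_i,v_i,\rho)=O(\tau\delta^{-2})$. Now \eqref{riccati} gives $|f^*v_i|^2=O(\delta^{2a_0+1})$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conj}]
We may assume $k<n$. Cover $V$ with countably many balls $O$. By Lemma \ref{cubic}, a minimizing ray in $O$ that has order at least $k$ and is not abnormal belongs to $O_\delta$ for every $\delta$. So the endpoints of these rays form a set of upper Minkowski dimension at most $n-k-1$.
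\end{proof}

\section{Structure in every codimension}

\begin{proof}[Proof of Theorem \ref{strata}]
Let $v_1,\dots,v_j\in W_q$ be orthonormal. There are finitely many rays $x_0,\dots,x_e\in Q_q$, numbers $\mu_{il}$ and covectors $\kappa_{il}\in K_{x_l}$ such that
\[
v_i=\sum_l\big(\mu_{il}(\xi_l-\xi_0)+\kappa_{il}\big).
\]
Here we write $\xi_l,F_l,t_l$ for the values at $x_l$. Choose charts of $V$ and regard all the $x_l,\mu_{il},\kappa_{il}$ as independent variables, with $v_i$ defined by this formula. Put $\Phi=F_0$. Let $\Psi$ consist of $F_l-F_0$, of $t_l-t_0$, and of the coefficients of the forms $\la\kappa_{il},dF_l\ra$. It vanishes at our configuration. Using \eqref{gauss}, we have
\begin{align}
\la\xi_l-\xi_0,d\Phi\ra&=d(t_l-t_0)-\la\xi_l,d(F_l-F_0)\ra,\label{diff}\\
\la\kappa_{il},d\Phi\ra&=\la\kappa_{il},dF_l\ra-\la\kappa_{il},d(F_l-F_0)\ra.\notag
\end{align}
So the forms $\la v_i,d\Phi\ra$ are generated by $\Psi$.

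Countably many compact sets $Z$ contain all such configurations. Lemma \ref{bracket}(a), with $b=0$, gives the first bound. If the $v_i$ lie in $\D_q^\perp$, then $j<n$, and Lemma \ref{bracket}(b) gives the second bound. The last assertion follows from \eqref{ab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mink}]
We may assume that $C$ lies in our chart. The set $Q_C$ of Lemma \ref{compact} is covered by the interiors of finitely many balls $O$ of special coordinates. So the proof of Theorem \ref{conj} gives the bound for $C\cap\Conj_k$.

A point of $\Cut\setminus\Cleave$ belongs to $\Conj_1$, or belongs to $\Abn$, or has at least three minimizers. We have just dealt with $\Conj_1$. By \eqref{ab}, a point of $C\cap\Abn$ has a ray $y\in Q_C$ and a unit covector $v$ with $A(y)v=0$ and $f^*v=0$. Lemma \ref{bracket}(b), with $z=(y,v)$, $\Psi=Av$ and $b=0$, gives the bound $n-2$ for these points.

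The remaining points $q$ have three distinct rays in $Q_C$. Let $a$ be an exponent for which Proposition \ref{approx} holds with $k=1$ in all our balls, and put $b=a+1$. For each $\delta$ we distinguish two cases.

\emph{Two of the covectors are within $\delta^b$ of each other.} For small $\delta$ the two rays lie in the same ball $O$. Their coordinates satisfy $y_2-y_1=\sigma v$, with $|v|=1$ and $0<\sigma\le\delta^b$. Since $\nabla S(y_1)=\nabla S(y_2)=q$, we have $A(y_1)v=O(\sigma)$. The function $S(y)-\la q,y\ra$ is critical at both points, with the same value $u(q)-\frac L2|q|^2$. By Rolle's theorem, its third derivative along the segment $[y_1,y_2]$ vanishes somewhere. Thus $D^3S(y_1)(v,v,v)=O(\sigma)$, and $y_1\in O_\delta$. So these points $q$ form an $(n-2)$-thin family.

\emph{The three covectors are at least $\delta^b$ apart.} Take the three rays as variables, with $\Phi=F_0$ and $\Psi=(F_l-F_0,\,t_l-t_0)_{l=1,2}$. By \eqref{diff}, Lemma \ref{bracket}(b) applies with $k=1$ to each difference $\xi_i-\xi_l$. It gives an exponent $a'$ such that the triples with some $|f^*(\xi_i-\xi_l)|\le\delta^{a'}$, $i\ne l$, have $(n-2)$-thin image.

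For the other triples, the three points $f^*\xi_l$ lie on the unit sphere of $\varphi^*$ and are at least $\delta^{a'}$ apart. By strong convexity, the height of their triangle over its longest side is at least a constant times $\delta^{2a'}$. So for small $\delta$,
\[
|(\xi_1-\xi_0)\wedge(\xi_2-\xi_0)|\ge\delta^{3a'+1}.
\]
Since $\Psi=0$ at these triples, Lemma \ref{bracket}(a) with $k=2$ shows that their image is also $(n-2)$-thin.
\end{proof}

\begin{proof}[Proof of Corollary \ref{integer}]
The upper bound is Theorem \ref{conj} if $k\ge1$. If $k=0$, it is Theorem \ref{strata} with $j=1$.

Let $t_{\rm cut}(\lambda)=\sup\{t:(t,\lambda)\in Q\}$. In an ideal manifold the interior points of a minimizer are regular \cite[Chapter 8]{ABB}. Moreover $Q$ is closed, and it contains a neighbourhood of each minimizing ray with a regular endpoint. Hence $t_{\rm cut}$ is continuous, and its graph is $Q\cap F^{-1}(\Cut)$.

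Take a ray $x=(t_{\rm cut}(\lambda),\lambda)$ of order $k$ with $F(x)\in U$. Since $dF(\partial_t)\ne0$, there is a submanifold $\Sigma'\subset\Sigma$ through $\lambda$, of dimension $n-k-1$, such that $F$ embeds a neighbourhood of $x$ in $(0,\infty)\times\Sigma'$. Near $x$, the graph of $t_{\rm cut}$ over $\Sigma'$ has dimension at least $n-k-1$. It is mapped into $\Cut\cap U$.
\end{proof}

\section{Abnormal minimizers in step 2}

\begin{proof}[Proof of Theorem \ref{step2}(a)]
A normal minimizer is a smooth embedded arc, so it lies in a chart on which $E$ is trivial. So do the projections of nearby rays, and countably many such charts suffice. Fix one. Let $X(q)$ be the matrix with columns $X_i$, and put $\mathcal L=\varphi^2/2$ and $J=\sum c_iDX_i$. Parametrized by $s\in[0,1]$, the rays are the solutions of
\[
\dot q=Xc,\qquad\dot\zeta=-J^T\zeta+\mathcal L_q,\qquad X^T\zeta=\mathcal L_c,
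\]
with $q(0)=p$, $\zeta(0)=\lambda$ and $H(\lambda)>0$. Along such a solution, solve $\dot\eta=-J^T\eta$ with $\eta(0)=\mu$, and put
\[
\Phi(\lambda,\mu)=q(1),\qquad\psi_s(\lambda,\mu)=X(q(s))^T\eta(s).
\]
The curve is abnormal if and only if all the $\psi_s$ vanish for some $\mu\ne0$. Fix such a pair $(\lambda,\mu)$, with corank at least $r$. We will prove that
\begin{equation}\label{goal}
\dim d\Phi\Big(\bigcap_s\ker d\psi_s\Big)\le n-r-2 .
\end{equation}
Finitely many rational times give the same intersection, and there are countably many finite sets of rational times. So the theorem follows from \eqref{goal} and Corollary \ref{exact}.

\emph{The linearized equations.} By a Volterra operator we mean a map $g\mapsto\int_0^s\mathsf k(s,s')g(s')\,ds'$ with a smooth kernel. Let $\dot R=JR$ with $R(0)=I$, and put $B(s)=R(s)^{-1}X(q(s))$. Denote by primes the derivatives in a direction $(\lambda',\mu')$. By variation of constants, $q'(s)=R(s)\int_0^sBc'$. Likewise, $\zeta'-R^{-T}\lambda'$ and $\eta'-R^{-T}\mu'$ are Volterra operators applied to $c'$. Consequently
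\begin{equation}\label{lin}
\mathcal L_{cc}\,c'=B^T\lambda'+\mathcal K_1c',\qquad\psi'=B^T\mu'+\mathcal K_2c',
\end{equation}
for Volterra operators $\mathcal K_1,\mathcal K_2$. The $i$-th component of $\psi'$ is $\la\eta',X_i\ra+\la\eta,DX_i\cdot q'\ra$. So the kernel of $\mathcal K_2$ at $(0,0)$ is the skew-symmetric matrix
\[
\Omega_{ij}=\la\mu,\,DX_i\cdot X_j-DX_j\cdot X_i\ra=\la\mu,[X_j,X_i](p)\ra .
\]
The covector $\mu\neq0$ annihilates $\D_p$, and the step at $p$ is $2$. Hence $\Omega\ne0$.

Consider the space of functions
\[
\mathcal X=\{B^T\lambda':\lambda'\in T_p^*M\}\subset C^0([0,1],\RR^m).
\]
Its dimension is the rank of $d\End$, which is at most $n-r$. The values at $s=0$ of its elements fill $\RR^m$, because $X(p)$ is injective.

The operator $\mathcal L_{cc}-\mathcal K_1$ is invertible on continuous functions. Put $\mathcal T=\mathcal K_2(\mathcal L_{cc}-\mathcal K_1)^{-1}$. By \eqref{lin}, the function $g=B^T\lambda'$ determines $c'$, and hence $q'(1)$, linearly. If $\psi'\equiv0$, then $\mathcal Tg=-B^T\mu'\in\mathcal X$. So \eqref{goal} follows if we show that
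\[
\mathcal X'=\{g\in\mathcal X:\mathcal Tg\in\mathcal X\}
\]
has codimension at least $2$ in $\mathcal X$.

\emph{Counting dimensions.} Let $G$ be the inverse of the positive definite matrix $\mathcal L_{cc}$ at $s=0$. If $g=s^ie+O(s^{i+1})$, then
\[
\mathcal Tg=\frac{s^{i+1}}{i+1}\,\Omega Ge+O(s^{i+2}).
\]
Thus for $g\in\mathcal X$,
\[
\mathcal T^ig=\frac{s^i}{i!}\,(\Omega G)^ig(0)+O(s^{i+1}).
\]
The matrix $\Omega G$ is similar to the nonzero skew-symmetric matrix $G^{1/2}\Omega G^{1/2}$. So all its powers have rank at least $2$. For each $i$, the space $\mathcal T^i\mathcal X$ therefore contains two functions of order $s^i$ with independent leading coefficients. It follows that
\[
\mathcal X_l=\mathcal X+\mathcal T\mathcal X+\dots+\mathcal T^l\mathcal X
\]
has dimension at least $2l$.

Suppose that $\mathcal X=\mathcal X'+\RR g_0$. By induction, $\mathcal X_l$ is then spanned by $\mathcal X$ and $\mathcal Tg_0,\dots,\mathcal T^lg_0$. So $2l\le n+l$ for every $l$, which is absurd.
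\end{proof}

\begin{proof}[Proof of Theorem \ref{step2}(b)]
As $u$ is locally Lipschitz off $p$, Lemma \ref{compact} shows that all minimizers are normal. So part (a) gives $\dim\Abn\le n-3$.

By Theorem \ref{conj}, it remains to consider an abnormal minimizer $\gamma$ of order at least $k$. Use an orthonormal frame and controls in $L^2$. The rays over $\gamma$ correspond to the multipliers $\zeta$ of the energy, which satisfy $c=\zeta\circ d\End$. Fix one of them, and fix $0\ne\eta\in\mathrm{Ab}_\gamma$. Each $\zeta+\sigma\eta$, $\sigma\in\RR$, is again a multiplier. Its second variation is
\[
I_\sigma(w)=\|w\|^2-\la\zeta+\sigma\eta,\,d^2\End(w,w)\ra,\qquad w\in\ker d\End .
\]
This form is a compact perturbation of the identity. Linearizing the multiplier equation shows that the order of the corresponding ray is the corank of $\gamma$ plus the nullity of $I_\sigma$.

We use Goh's condition in the following form \cite[Chapter 20]{AS}. If the adjoint solution ending at $\eta$ does not annihilate all the $[X_i,X_j]$ along $\gamma$, then $\la\eta,d^2\End\ra$ has infinite positive and negative index on $\ker d\End$. This applies in step $2$. So the negative index of $I_\sigma$, which is always finite, tends to infinity with $\sigma$.

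If the nullity of $I_\sigma$ were constant, its index would be constant too. Hence the rays over $\gamma$ do not all have the same order, and one of them has order at least $k+1$. Then $\dim W_q\ge k+1$ at the endpoint $q$, and Theorem \ref{strata} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{codim3}]
Take as remainder $\Abn\cup\Conj_2\cup\{q:\dim W_q\ge3\}$. It has dimension at most $n-3$ by Theorems \ref{conj}, \ref{strata} and \ref{step2}. Sort the other cut points by their number of minimizers. The remaining assertions follow from Theorem \ref{mink} and the paragraph after Lemma \ref{compact}.
\end{proof}

\section{Further questions}

All our estimates pass through the exponential map, so they say nothing about minimizers that are not normal. Such minimizers occur from step $3$ on, and the size of their set of endpoints is the subject of the minimizing Sard problem.

In step $2$, we have bounded the Hausdorff dimension of $\Abn$ by $n-3$, but its local Minkowski dimension only by $n-2$. We do not know whether the second bound can be lowered to $n-3$. Nor do we know whether the bound $n-r-2$ of Theorem \ref{step2}(a) is attained for $r\ge2$.

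\end{document}
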